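\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Oscr{\mathcal O}
\def\Sscr{\mathcal S}
\def\Tscr{\mathcal T}
\def\Uscr{\mathcal U}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\Dsg{D_{\operatorname{Sg}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\cone}{cone}

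\title{On recovering a cone from its singularity category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, over an algebraically closed field of characteristic zero, homogeneous isolated Gorenstein singularities other than quadrics are distinguished by their DG singularity categories, in any dimension and codimension. Over $\QQ$ this fails for twisted forms of an example of Iyama and Yoshino. The same method shows that a Fano manifold $X$ of dimension $n\ge 3$ with $h^0(-K_X)\ge n+2$ is determined by $n$ and the orthogonal of $\Oscr_X$ in its derived category.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We work over a perfect field $k$. This paper is about the following singularities.

\begin{example}\label{ex1}
Let $X\subset\PP^N$ be a smooth variety whose homogeneous coordinate ring $A$ is Gorenstein, and let $R=\widehat A$. For instance $X$ may be a canonical curve, a projectively normal K3 surface, a Grassmannian, or the $m$-th Veronese embedding of $\PP^{n-1}$ with $m\mid n$. For $(n,m)=(3,3)$ and $(4,2)$ we obtain the two examples of Iyama and Yoshino \cite{IY}.
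\end{example}

\begin{example}\label{ex2}
Let $D$ be a central division algebra of degree three over $k$, and let $R_D$ be the completed anticanonical ring of its Severi--Brauer surface. This is a twisted form of the first Iyama--Yoshino example.
\end{example}

Keller, Murfet and Van den Bergh \cite{KMV} describe the singularity categories of the Iyama--Yoshino examples as orbit categories of generalized Kronecker quivers. The ring is no longer visible in such a description, and one would like to know whether it has really been lost.

For isolated complex hypersurface singularities the answer is known. Hua and Keller \cite{HK} identify the zeroth Hochschild cohomology of the DG-category $\Dsg(R)$ with the Tyurina algebra, and then use the Mather--Yau theorem to recover $R$ when its dimension is given. Kalck \cite{Kalck} proves that equivalences between isolated Gorenstein singularities of different dimensions are accounted for by Kn\"orrer periodicity, and he records that no other Gorenstein examples are known. The argument of Hua and Keller does not extend to arbitrary Gorenstein rings. In general $\HH^0$ is an extension of a finite dimensional quotient of $R$ and a space of torsion classes in Hochschild homology, and we have no Mather--Yau theorem for it.

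Our main result answers the question for the rings of Example \ref{ex1}. Here and below $\cong$ between categories means a $k$-linear quasi-equivalence of DG-enhancements.

\begin{theorem}\label{main} \textup{(see \S\ref{secungraded})}
Assume that $k$ has characteristic zero. Let $A$, $B$ be commutative graded Gorenstein algebras, finitely generated in degree one, with an isolated singularity of multiplicity at least three. Assume that $\Dsg(\widehat A)\cong\Dsg(\widehat B)$.
\begin{enumerate}
\item If $k$ is algebraically closed then $A\cong B$.
\item The same holds for arbitrary $k$, unless $(\Proj A,\Oscr(1))$ is a del Pezzo variety of dimension at least two and degree at least five.
\end{enumerate}
\end{theorem}

The hypothesis on the multiplicity only excludes quadrics, to which Kn\"orrer periodicity applies. The exception in (2) cannot be dropped.

\begin{theorem}\label{counter} \textup{(see \S\ref{secIY})}
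In Example \ref{ex2} we have $\Dsg(R_D)\cong\Dsg(R_{D^\circ})$, but the $k$-algebras $R_D$ and $R_{D^\circ}$ are not isomorphic.
\end{theorem}

For $k=\QQ$ these are three-dimensional complete isolated Gorenstein singularities which are not even isomorphic as rings. As far as we know, this is the first singular equivalence between non-isomorphic complete local Gorenstein rings which are not hypersurfaces. It is a twisted form of the functor which gives the square root of the Auslander--Reiten translate in \cite{KMV}.

\medskip

On the way to Theorem \ref{main} we prove a graded version. It holds in any characteristic and does not require generation in degree one.

\begin{theorem}\label{graded} \textup{(see \S\ref{proofgraded})}
Let $A$, $B$ be finitely generated commutative connected graded Gorenstein algebras of dimension $d$ with an isolated singularity. Assume that $\dim A_1>d$ and that the Gorenstein parameter of $A$ is at most $d-3$. If there is an equivalence $\Dsg^{\gr}(A)\cong\Dsg^{\gr}(B)$ which commutes with the shift $?(1)$, then $A\cong B$ as graded algebras.
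\end{theorem}

Bondal and Orlov \cite{BO} reconstruct a Fano manifold from its derived category. Combining Theorem \ref{graded} with \cite{Orlov} we find that much less is needed.

\begin{corollary}\label{fano} \textup{(see \S\ref{secfano})}
Let $X$ be a smooth Fano variety of dimension $n\ge3$ in characteristic zero.
\begin{enumerate}
\item If $h^0(\omega_X^{-1})\ge n+2$ then the DG-category ${}^\perp\Oscr_X\subset D^b(\coh X)$ determines $X$ among smooth Fano varieties of dimension $n$.
\item If $\omega_X^{-1}=L^a$ with $1\le a\le n-2$ and $h^0(L)\ge n+2$, then the Kuznetsov component ${}^\perp\langle L^{1-a},\dots,\Oscr_X\rangle$, together with its rotation functor, determines $(X,L)$ among all such pairs of dimension $n$.
\end{enumerate}
\end{corollary}

Categorical Torelli theorems of this kind have so far been proved one family at a time; see \cite{PS} for a survey. For hypersurfaces (2) is due to Huybrechts and Rennemo \cite{HR}. Their method, which uses the Jacobian ring, is developed further in \cite{Pirozhkov,LRZ,Lin}, where weights are allowed and the rotation functor can often be omitted. The analogue of (1) for quartic del Pezzo surfaces is due to Elagin \cite{Elagin}.

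\medskip

Our substitute for the Mather--Yau theorem is the formula
\begin{equation}\label{formula}
A=\HH^0\bigl(\Dsg(A)\big/\Sym A_1\bigr)
\end{equation}
(Proposition \ref{relative}), where the right hand side is graded Hochschild cohomology relative to the polynomial ring $\Sym A_1$. To use it we must show that the action of $\Sym A_1$, with all its higher homotopies, is intrinsic to the category. In the graded case this follows from an estimate on weights. In the ungraded case we must first recover the filtration by weights, and we do so by comparing the Euler derivations of $A$ and $B$.

The link between actions of a polynomial ring and curved deformations with parameters of degree two is familiar from matrix factorizations (see e.g.\ \cite{Preygel}). To transport such deformations we use Keller's method \cite{Keller03}.

Note that in Theorem \ref{main} both rings are assumed to be homogeneous. We do not know whether the conclusion holds for arbitrary isolated Gorenstein singularities over an algebraically closed field.

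\section{Notations and conventions}
We call internal degrees \emph{weights}, to distinguish them from cohomological degrees. We put $M(1)_j=M_{j+1}$ and $A^e=A\otimes_kA^\circ$. Two DG-functors are called isomorphic if the corresponding bimodules are isomorphic in the derived category.

By a \emph{cone} we mean a finitely generated commutative Gorenstein algebra $A=k\oplus A_1\oplus\cdots$ such that the singular locus of $\Spec A$ consists of the point $A_{>0}$. It is \emph{homogeneous} if it is generated by $A_1$. We write $d$ for its dimension and $a$ for its Gorenstein parameter, so that $\omega_A=A(-a)$, and we put
\[
s=s(A)=d-a.
\]
If $A$ is homogeneous then $\dim A_1>d$, and $s$ is the degree of the numerator of the Hilbert series. In that case $s\ge2$ if and only if the multiplicity is at least three.

If $\Gamma$ is a DG-category and $M$ is a bimodule, then $C(\Gamma,M)$ is the normalized Hochschild cochain complex, and $C(\Gamma)=C(\Gamma,\Gamma)$. If $\Gamma$ and $M$ carry weights, then $C_j\subset C$ consists of the cochains which raise weights by $j$, and $C^{\gr}=\bigoplus_jC_j$. When $\Gamma$ is homologically smooth the inclusion $C^{\gr}\subset C$ is a quasi-isomorphism, since the diagonal bimodule is compact.

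\section{The Hochschild cohomology of the singularity category}
\subsection{A model for the singularity category}
Let $A$ be a cone and let $P$ be the minimal graded free resolution of $k$. Put
\[
G=A\oplus P,\qquad G^\vee=\Hom_A(G,A),\qquad\Gamma=\End_A(G),
\]
where $\Hom$ denotes the sum of the components of all weights. We view $\Gamma$ as a DG-category with the two objects $A$ and $P$. If $e$ is the projection on $A$, then $G=\Gamma e$, $G^\vee=e\Gamma$ and $A=e\Gamma e$. Let
\[
\Sscr=\Sscr_A=\cone(G\otimes_AG^\vee\to\Gamma),
\]
with the multiplication of the trivial extension $\Gamma\oplus(G\otimes_AG^\vee)[1]$. This is an $A$-linear DG-category with weights. Since $G$ is K-flat over $A$, the obvious functor from Drinfeld's quotient \cite{Drinfeld} of $\Gamma$ by the object $A$ to $\Sscr$ is a quasi-equivalence.

By \cite[Prop.\ A.2, A.8]{KMV} the categories $\Dsg(A)$ and $\Dsg(\widehat A)$ agree up to direct summands and are classically generated by $k$. Likewise the $k(j)$ classically generate $\Dsg^{\gr}(A)$. So if we forget the weights, then $\Gamma$ and $\Sscr$ are Morita equivalent to $D^b(\operatorname{mod}A)$ and $\Dsg(\widehat A)$ respectively. It follows that $\Gamma$ is smooth \cite[Thm 6.3]{Lunts}, and hence so is its localization $\Sscr$ \cite[Prop.\ 3.10]{Keller11}. We write
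\[
H^i=H^i_A=\HH^i(\Sscr)=\bigoplus_jH^i_j.
\]
There is a morphism of Gerstenhaber algebras $\HH^\ast(A)\to H^\ast$ (see \cite{Keller03}). It is induced by
\begin{equation}\label{zigzag}
C(A)\xleftarrow{\ \sim\ }C(\Gamma)\longrightarrow C(\Gamma,\Sscr)\xleftarrow{\ \sim\ }C(\Sscr).
\end{equation}

\subsection{An exact sequence}
The next result is essentially Keller's comparison theorem \cite{Keller18}, combined with Buchweitz's description of Tate cohomology \cite{Buchweitz}. We include a proof because we will need to refine it.

\begin{proposition}\label{les}
There is a long exact sequence of graded $A$-modules
\[
\cdots\to\HH_{d-i}(A)(a)\to\HH^i(A)\to H^i\to\HH_{d-i-1}(A)(a)\to\cdots
\]
The $H^i$ are finite dimensional, and $(H^i_j)^\ast\cong H^{2d-1-i}_{-j-2a}$.
\end{proposition}
\begin{proof}
For a complex $L$ of graded $A^e$-modules consider the natural map of $\Gamma$-bimodules
\begin{equation}\label{ev}
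G\otimes_AL\otimes_AG^\vee\to\Hom_A(G,G\otimes_AL).
\end{equation}
It is a quasi-isomorphism for $L=A^e$, as $G$ has finitely generated terms and bounded cohomology. Since $\Gamma e\otimes_A-$ is fully faithful on derived categories, applying $C^{\gr}(\Gamma,-)$ to the right hand side gives
\[
\RHom_{\Gamma\otimes A}(G,G\otimes_AL)=\RHom_{A^e}(A,L).
\]
In particular
\begin{equation}\label{W}
W:=C^{\gr}(\Gamma,G\otimes_kG^\vee)\simeq\RHom_{A^e}(A,A^e)\simeq A(a)[-d].
\end{equation}
Now let $L$ be a free resolution of $A$. As $\Gamma$ is smooth, $C^{\gr}(\Gamma,-)$ commutes with $-\otimes_{A^e}L$ up to quasi-isomorphism. So it sends \eqref{ev} to the canonical map
\[
\RHom_{A^e}(A,A^e)\otimes^{L}_{A^e}A\to\RHom_{A^e}(A,A).
\]
The cone of \eqref{ev} is quasi-isomorphic to $\Sscr$, and we obtain the long exact sequence.

We also see that $H^\ast$ is the Tate cohomology $\widehat{\operatorname{Ext}}{}^\ast_{A^e}(A,A)$. The ring $A^e$ is Gorenstein of dimension $2d$ with parameter $2a$, and away from the vertex $A$ is locally of finite projective dimension over it. The remaining assertions are therefore Auslander duality (the graded form of \cite[Lemma 3.10]{Yoshino}), applied to a high syzygy of $A$.
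\end{proof}

The normalized chain complex shows that $\HH_q(A)$ has weights $\ge q$. This yields the following estimate.

\begin{corollary}\label{estimate}
The map $\HH^i(A)_j\to H^i_j$ is injective for $i+j<s$ and surjective for $i+j<s-1$. In particular, if $s\ge2$ then $H^0_{\le0}=k$, $A_1\subset H^0_1$ and
\begin{equation}\label{vanish}
H^i_j=0\qquad\text{for }i<0,\ i+j\le0.
\end{equation}
If $s\ge3$ then $H^0_1=A_1$.
\end{corollary}

\section{Hochschild cohomology relative to the linear forms}
\subsection{Some preliminaries on Maurer--Cartan elements}\label{secMC}
The Hochschild complex $C$ of a DG-category is a brace algebra \cite{GV}, with differential $\delta$, cup product $\cup$ and braces $f\{g_1,\dots,g_m\}$. Let $u_1,\dots,u_n$ be variables of degree $2$ and weight $-1$. A \emph{Maurer--Cartan element} is a series $w=\sum_{\alpha\neq0}w_\alpha u^\alpha\in C[[u]]$ of total degree two such that
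\[
\delta w+w\{w\}=0.
\]
Thus $w_\alpha$ has degree $2-2|\alpha|$, and the coefficients of the $u_i$ define classes in $\HH^0$. We call these the \emph{linear terms} of $w$.

We write $H^\ast(w)$ for the cohomology of $C[[u]]$ with respect to $\delta+[w,-]$. This is the Hochschild cohomology of the curved deformation defined by $w$. It is a ring under the product $f\cup g\pm w\{f,g\}$. A quasi-isomorphism $\phi$ of brace algebras induces a ring isomorphism $H^\ast(w)\cong H^\ast(\phi w)$, as one sees from the complete $u$-adic filtration.

If $w_\alpha\in C_{|\alpha|}$ for all $\alpha$, then we say that $w$ has \emph{weight zero}. In that case the subcomplex $\bigoplus_\ell\prod_\alpha C_{\ell+|\alpha|}u^\alpha$ gives a ring $H^\ast_{\gr}(w)$ with weights $\ell$, which has the analogous invariance property.

\medskip

Let $N$ be a bimodule which defines a Morita equivalence between $\Sscr_A$ and $\Sscr_B$. Let $\Uscr$ be the upper triangular DG-category obtained by gluing $\Sscr_A$ and $\Sscr_B$ along $N$. Restriction is a surjective morphism of brace algebras
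\begin{equation}\label{triangular}
C(\Uscr)\to C(\Sscr_A)\times C(\Sscr_B),
\end{equation}
and by \cite{Keller03} both its components are quasi-isomorphisms. This identifies the Gerstenhaber algebras $H^\ast_A$ and $H^\ast_B$. If $N$ carries weights then the same holds for $C^{\gr}$.

\begin{lemma}\label{lift}
Assume that $s(A)\ge2$ and that $N$ carries weights. Let $w\in C(\Sscr_A)[[u]]$ and $w'\in C(\Sscr_B)[[u]]$ be Maurer--Cartan elements of weight zero with the same linear terms. Then $H^\ast_{\gr}(w)\cong H^\ast_{\gr}(w')$.
\end{lemma}
\begin{proof}
It is enough to lift $(w,w')$ along \eqref{triangular} to a Maurer--Cartan element of weight zero. The coefficients of the $u_i$ lift to cocycles, since their classes agree.

Suppose that we have a lift modulo $(u)^m$, with $m\ge2$. Choose arbitrary lifts of weight $m$ of the coefficients of order $m$. For $|\alpha|=m$ the coefficient of $u^\alpha$ in the Maurer--Cartan equation is then a cocycle of degree $3-2m$ and weight $m$ in the kernel $K$ of the graded version of \eqref{triangular}. The long exact cohomology sequence gives $H^{i+1}(K)\cong H^i_A$. So the class of this cocycle lies in $H^{2-2m}_m$, which is zero by \eqref{vanish}. Hence we may correct our choices by elements of $K$.
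\end{proof}

\subsection{The reconstruction formula}
Let $V\subset A_1$ be a subspace with basis $x_1,\dots,x_n$. The $x_i$ are central in $\Sscr$. Viewing them as cochains without arguments, we get a Maurer--Cartan element of weight zero
\[
w_V=\sum_ix_iu_i\in C(\Sscr)[[u]]
\]
and a ring homomorphism $A\to H^0_{\gr}(w_V)$. The precise form of \eqref{formula} is as follows.

\begin{proposition}\label{relative}
Assume that $n>d$. Then $A\to H^0_{\gr}(w_V)$ is an isomorphism and $H^{-1}_{\gr}(w_V)=0$. If $V$ generates $A$ then also $H^1_{\gr}(w_V)=0$.
\end{proposition}
\begin{proof}
Let $\theta_i$ be the operator on the bar resolution of $\Gamma$ which inserts $x_i$ in all possible places, with the usual signs. The $\theta_i$ anticommute and have square zero, and $\theta_i$ is a null-homotopy for $x_i\otimes1-1\otimes x_i$. So if $A$ acts centrally on a bimodule $M$, then the $\theta_i$ make $C^{\gr}(\Gamma,M)$ into a DG-module over the exterior algebra $\Lambda=\Lambda(\iota_1,\dots,\iota_n)$. Here $\iota_i$ has degree $-1$ and weight $1$. The same applies to $A$ and $\Sscr$ in place of $\Gamma$.

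For a DG $\Lambda$-module $Y$ with weights we put
\[
Y^{h}=\bigoplus_\ell\prod_\alpha Y_{\ell+|\alpha|}u^\alpha,\qquad\text{with differential }\delta+\sum_iu_i\iota_i.
\]
This construction preserves cones and quasi-isomorphisms, and $C^{\gr}(\Sscr)^h$ computes $H^\ast_{\gr}(w_V)$. The maps \eqref{zigzag} are $\Lambda$-linear, so there is a distinguished triangle
\[
C^{\gr}(\Gamma,G\otimes_AG^\vee)^h\to C^{\gr}(A)^h\to C^{\gr}(\Sscr)^h\to
\]
The middle term lives in degrees $\ge0$. Its $H^0$ is $A$, and its $H^1$ consists of the derivations of $A$ which vanish on $V$. It is therefore sufficient to show that the first term has no cohomology in degrees $>d-n$.

\medskip

Let $\widetilde A=A^e\langle\theta_1,\dots,\theta_n\rangle$ be the Koszul complex on the $x_i\otimes1-1\otimes x_i$. The operators on the bar resolution make the complex $W$ of \eqref{W} into a DG $\widetilde A$-module. Since $\widetilde A$ lives in degrees $\le0$, truncation shows that $W\simeq A(a)[-d]$ as an $\widetilde A$-module.

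Let $L$ be a semi-free resolution of $A$ over $\widetilde A$, with weights $\ge0$. It is also semi-free over $A^e$, so as in the proof of Proposition \ref{les} we have quasi-isomorphisms
\[
W\otimes_{A^e}L\to C^{\gr}(\Gamma,G\otimes_AL\otimes_AG^\vee)\to C^{\gr}(\Gamma,G\otimes_AG^\vee).
\]
The first two complexes carry two null-homotopies for $x_i\otimes1-1\otimes x_i$, one from the bar resolution and one from $L$. If we let $\iota_i$ act by their difference then both maps are $\Lambda$-linear. Hence
\[
C^{\gr}(\Gamma,G\otimes_AG^\vee)\simeq Y(a)[-d],\qquad Y=A\otimes_{A^e}L,
\]
where $\iota_i$ acts on $Y$, up to sign, through the action of $\theta_i$ on $L$. We must show that $Y^h$ has no cohomology in degrees $>-n$.

\medskip

First consider $\overline Y=k\otimes_{A^e}L=k\otimes_A(L\otimes_Ak)$. The complex $L\otimes_Ak$ is a semi-free resolution of $k$ over the Koszul complex $A\langle\theta_1,\dots,\theta_n\rangle$ on the $x_i$. The $x_i$ are part of a minimal system of generators of $A_{>0}$, so Tate's acyclic closure of $k$ is another such resolution. By the theorem of Gulliksen and Schoeller \cite[Thm 6.3.5]{Avramov} the latter is a minimal complex of $A$-modules. Thus $\overline Y\simeq\Lambda\otimes_kZ$ with zero differential, where $Z$ lives in degrees $\le0$. By the exactness of the Koszul complex of $k[u]$, the cohomology of $\overline Y^h$ is $\iota_1\cdots\iota_n\otimes Z$. It lives in degrees $\le-n$.

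Now filter $Y$ by the $Y^{(r)}=A_{\ge r}\otimes_{A^e}L$. The subquotients are the $A_r\otimes_k\overline Y$. So the complexes $(Y/Y^{(r)})^h$ have no cohomology in degrees $>-n$, and the transition maps between them are surjective on $H^{-n}$. The filtration of $Y$ is finite in each weight, so in each weight $Y^h$ is the limit of this tower of surjections. The Milnor sequence finishes the proof.
\end{proof}

\begin{remark}
For a hypersurface $f=0$ the mechanism is easy to see. The relations in the Tyurina algebra are $f=0$ and $t\,\partial_if=0$, where $t$ is the periodicity class. Twisting by $w_V$ replaces the latter by $u_i+t\,\partial_if=0$. These equations eliminate the $u_i$ and impose nothing on the $x_i$.
\end{remark}

\subsection{Proof of Theorem \ref{graded}}\label{proofgraded}
\begin{lemma}\label{strict}
An equivalence $\Dsg^{\gr}(A)\cong\Dsg^{\gr}(B)$ which commutes with $?(1)$ gives a Morita equivalence between $\Sscr_A$ and $\Sscr_B$, defined by a bimodule with weights.
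\end{lemma}
\begin{proof}
Let $\Sscr^{\ZZ}$ be the covering of $\Sscr$ defined by the weights. Its objects are the $A(j)$ and $P(j)$. It is Morita equivalent to $\Dsg^{\gr}(A)$, and $?(1)$ is a strict automorphism of it.

Represent the equivalence by a cofibrant $\Sscr_A^{\ZZ}$-$\Sscr_B^{\ZZ}$-bimodule $N$, and let $\sigma N$ be its twist by the shift on both sides. By hypothesis there is a quasi-isomorphism $N\to\sigma N$. The colimit of $N\to\sigma N\to\sigma^2N\to\cdots$ is quasi-isomorphic to $N$ and strictly isomorphic to its own twist. A bimodule with such an isomorphism is the same thing as an $\Sscr_A$-$\Sscr_B$-bimodule with weights.
\end{proof}

Now let $A$, $B$ be as in Theorem \ref{graded}. The Serre functor of $\Dsg^{\gr}(A)$ is $?(-a)[d-1]$ (see \cite[\S5.3]{KMV}). No non-zero power of $?(1)$ fixes $k$, since $\bigoplus_j\Hom(k,k(j))$ is finite dimensional. Hence $A$ and $B$ have the same Gorenstein parameter, and $s(A)=s(B)\ge3$.

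By Lemma \ref{strict} and Corollary \ref{estimate} we obtain an identification $A_1=H^0_1=B_1$. Choose corresponding bases. Proposition \ref{relative} and Lemma \ref{lift} then give
\[
A\cong H^0_{\gr}(w_{A_1})\cong H^0_{\gr}(w_{B_1})\cong B,
\]
which proves the theorem.

\section{Fano varieties}\label{secfano}
Let $X$ be a smooth Fano variety of dimension $n$ with $\omega_X^{-1}=L^a$, $a\ge1$. Assume that the powers of $L$ have no intermediate cohomology. In characteristic zero this follows from Kodaira vanishing. Then $A=\bigoplus_jH^0(X,L^j)$ is Gorenstein of dimension $n+1$ with parameter $a$, and it is regular outside the vertex. By \cite[Thm 2.5]{Orlov} we have
\[
\Dsg^{\gr}(A)\cong\Tscr:={}^\perp\langle L^{1-a},\dots,\Oscr_X\rangle\subset D^b(\coh X).
\]
By \cite[Lemma 5.2.1]{KMV} the shift $?(1)$ corresponds to the \emph{rotation functor}
\[
\sigma M=M'\otimes L,\qquad M'=\cone(\RHom(\Oscr_X,M)\otimes_k\Oscr_X\to M).
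\]
Thus Corollary \ref{fano}(2) is a special case of Theorem \ref{graded}. Part (1) follows from Theorem \ref{graded} with $L=\omega_X^{-1}$, because of the next lemma.

\begin{lemma}\label{serre}
If $a=1$ then $\sigma[-n]$ is the inverse Serre functor of the DG-category $\Tscr={}^\perp\Oscr_X$. Hence for varieties of the same dimension any equivalence ${}^\perp\Oscr_X\cong{}^\perp\Oscr_Y$ commutes with $\sigma$.
\end{lemma}
\begin{proof}
For $M,N\in\Tscr$ we have
\[
\RHom(\sigma M,N[n])=\RHom(M',N\otimes\omega_X[n])\simeq\RHom(N,M')^\ast\simeq\RHom(N,M)^\ast,
\]
where the last step uses $\RHom(N,\Oscr_X)=0$. These are quasi-isomorphisms of bimodules.
\end{proof}

\section{Forgetting the grading}\label{secungraded}
In this section $k$ has characteristic zero, and $A$, $B$ are homogeneous cones with $s\ge2$ such that $\Dsg(\widehat A)\cong\Dsg(\widehat B)$. We call $A$ \emph{exceptional} if $s=2$, $d\ge3$ and the multiplicity is at least five. Since $s=2$ means that $\omega_X=\Oscr_X(1-\dim X)$ for $X=\Proj A$, these are the rings excluded in Theorem \ref{main}(2).

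\subsection{Classes of low weight}
\begin{lemma}\label{low}
\begin{enumerate}
\item $H^1_j=0$ for $j<0$.
\item $H^{-2}=\HH_{d+1}(A)(a)$ has lowest weight $s+1$, and $\HH_{d+1}(A)_{d+1}$ surjects onto $\wedge^{d+1}A_1$.
\item If $A$ is not exceptional then $H^0_1=A_1$ and $H^1_0=\Der(A)_0$.
\item If $A$ is a hypersurface then $H^0$ is a local ring of embedding dimension $d+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-zero derivation of $A$ of negative weight is a constant vector field. It would make $\Spec A$ invariant under translation along a line, which is impossible since the singularity is isolated. So (1) follows from Corollary \ref{estimate}. For (2) use Proposition \ref{les} and the surjection $\HH_{d+1}(A)\to\Omega^{d+1}_A$, noting that $(\Omega_A^{d+1})_{d+1}=\wedge^{d+1}A_1\neq0$.

For (3) and (4) observe that the image of $H^i$ in $\HH_{d-i-1}(A)$ is torsion, i.e.\ a submodule of finite length.

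Suppose that $A$ is a complete intersection, with cotangent complex $\mathbb L$. We have $\HH_q(A)=\bigoplus_{p\le q}H_{q-p}(\wedge^p\mathbb L)$ (see \cite[\S3.5]{Loday}). Here $\wedge^p\mathbb L$ is a complex of free modules of length $p$ whose higher homology has finite length. For $p<d$ the acyclicity lemma shows that it resolves a module, and this module has positive depth. So $\HH_q(A)$ has no torsion for $q<d$. Together with Corollary \ref{estimate} this gives (4), as well as (3) for complete intersections.

If $s\ge3$ then (3) is contained in Corollary \ref{estimate}. If $s=2$ and the multiplicity is at most four, then $A$ has codimension at most two and so it is a complete intersection. There remains the case $s=2$, $d\le2$. Here we need that $\HH_q(A)_q$ contains no torsion for $q\le d-1\le1$. This is clear for $q=0$. If $dx$ is torsion for some $x\in A_1$, then so is its contraction $x$ with the Euler derivation, and hence $x=0$.
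\end{proof}

\begin{lemma}
$A$ and $B$ have the same dimension.
\end{lemma}
\begin{proof}
We argue as in \cite{Kalck}. The Serre functor of $\Dsg(\widehat A)$ is $[d-1]$. If the dimensions differ then the suspension functor is periodic. So $k$ has bounded Betti numbers over both rings, and both are hypersurfaces (see \cite[\S8.1]{Avramov}). This contradicts Lemma \ref{low}(4).
\end{proof}

\subsection{Comparing the Euler derivations}
We identify $H^\ast=H^\ast_A=H^\ast_B$ as in \S\ref{secMC}. This space has two gradings by weights, which need not be compatible. Let $F_A^j$ and $F_B^j$ be the corresponding subspaces of weight $\ge j$.

The derivation of $\Sscr_A$ which multiplies a morphism by its weight defines a class $\epsilon_A\in H^1$. The eigenvalues of $[\epsilon_A,-]$ are the $A$-weights. We define $\epsilon_B$ similarly. Put
\[
n^i(j,j')=\dim\gr^j_{F_A}\gr^{j'}_{F_B}H^i.
\]
This number does not depend on the order in which the two filtrations are used.

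\begin{lemma}\label{second}
Assume that $A$ is not exceptional. Then $A$ has a second grading, compatible with the first and with weights $\ge1$ on $A_1$, such that the part of $H^i$ of biweight $(j,j')$ has dimension $n^i(j,j')$.
\end{lemma}
\begin{proof}
By Lemma \ref{low} we have $\epsilon_B\equiv\vartheta$ modulo $F^1_A$, for some $\vartheta\in\Der(A)_0$. So $[\epsilon_B,-]$ preserves $F_A$ and induces $[\vartheta,-]$ on $\gr_{F_A}H^i=H^i$. It follows that $[\vartheta,-]$ is diagonalizable, and that its eigenvalue $j'$ has multiplicity $n^i(j,j')$ on $H^i_j$.

By Corollary \ref{estimate} for $B$, the eigenvalues on $H^0$ are non-negative integers and zero occurs only once. The unit accounts for this zero. So $\vartheta$ acts diagonally on $A_1\subset H^0$ with integer eigenvalues $\ge1$, and it is the Euler derivation of a second grading of $A$.

We may construct $\Sscr$ with both gradings, and this does not change $H^\ast$. The Euler derivations of $A$, $\Gamma$ and $\Sscr$ correspond under \eqref{zigzag}. Hence the second weights on $H^\ast$ are the eigenvalues of $[\vartheta,-]$.
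\end{proof}

\begin{proposition}\label{filtrations}
If neither $A$ nor $B$ is exceptional then $F_A=F_B$.
\end{proposition}
\begin{proof}
Let $b$ be the mean value of $j'-j$, where $(j,j')$ is counted with multiplicity $n^0(j,j')+n^{2d-1}(j,j')$. Let $a'$ be the Gorenstein parameter of $A$ for the second grading. Proposition \ref{les} holds with both gradings. In particular duality exchanges the biweights $(j,j')$ on $H^0$ and $(-j-2a,-j'-2a')$ on $H^{2d-1}$. Hence $b=a-a'$.

On $A$, and therefore on $\HH_{d+1}(A)$, the second weight is at least the first. By Lemma \ref{low}(2) we get
\[
n^{-2}(j,j')\neq0\ \Longrightarrow\ j'-j\ge b.
\]
Exchanging $A$ and $B$ exchanges $j$ and $j'$ and replaces $b$ by $-b$. So the opposite inequality holds as well.

Thus the two weights agree on $\HH_{d+1}(A)$, and hence on $\wedge^{d+1}A_1$. Since $\dim A_1>d$ and the second weights on $A_1$ are $\ge1$, they are all equal to $1$. So the two gradings of $A$ coincide and $n^i(j,j')=0$ for $j\neq j'$. This means that $F_A=F_B$.
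\end{proof}

\subsection{The non-exceptional case}
Put $C=C(\Sscr_A)$ and $F^mC=\bigoplus_{j\ge m}C_j$. We call a Maurer--Cartan element $w\in C[[u]]$ \emph{admissible} if $w_\alpha\in F^{|\alpha|}C$ for all $\alpha$, and the components of weight one of its linear terms form a basis of $A_1$.

\begin{lemma}\label{admissible}
If $w$ is admissible then $H^0(w)$ is a local ring, and its associated graded ring with respect to the radical is isomorphic to $A$.
\end{lemma}
\begin{proof}
Consider the subalgebra $E=\prod_\alpha(F^{|\alpha|}C)u^\alpha$ of $C[[u]]$. It contains $w$. By Corollary \ref{estimate} the complexes $(C/F^{|\alpha|}C)u^\alpha$ have no cohomology in total degrees $\le0$. The $u$-adic filtration then shows that $H^0(w)=H^0(E)$, for the differential $\delta+[w,-]$.

Each $H^i$ has only finitely many weights. So the cohomology of $E$ does not change if we replace $F^mC$ by $\prod_{j\ge m}C_j$. After this replacement $E$ is complete for the filtration by total weight.

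The associated graded complex computes the part of weight $\ge0$ of $H^\ast_{\gr}(w^0)$, where $w^0$ is the component of weight zero of $w$. By Lemma \ref{lift}, applied to the identity bimodule, we have $H^\ast_{\gr}(w^0)\cong H^\ast_{\gr}(w_{A_1})$. By Proposition \ref{relative} this is $A$ in degree $0$, and it vanishes in degrees $\pm1$.

Therefore $H^0(w)$ has a complete separated multiplicative filtration with associated graded ring $A$. As $A$ is generated by $A_1$, this is the filtration by the powers of the radical.
\end{proof}

\begin{proposition}\label{nonexc}
If neither $A$ nor $B$ is exceptional then $A\cong B$.
\end{proposition}
\begin{proof}
We use \eqref{triangular}. We will lift $w_{B_1}\in C(\Sscr_B)[[u]]$ to a Maurer--Cartan element $\widetilde w\in C(\Uscr)[[u]]$ whose image $w$ in $C[[u]]$ satisfies $w_\alpha\in F^{|\alpha|}C$.

Suppose that this has been done modulo $(u)^m$, with $m\ge1$. The kernel of $C(\Uscr)\to C(\Sscr_B)$ is acyclic, so $\widetilde w$ extends to a lift modulo $(u)^{m+1}$. Let $|\alpha|=m$. The Maurer--Cartan equation shows that $\delta w_\alpha\in F^mC$. Thus $w_\alpha$ defines a class in
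\[
H^{2-2m}(C/F^mC)=H^{2-2m}/F_A^m.
\]
For $m\ge2$ this group is zero by \eqref{vanish}. For $m=1$ the class is zero since $B_1\subset F^1_B=F^1_A$. So $w_\alpha-\delta\xi\in F^mC$ for some $\xi$. We lift $(\xi,0)$ along \eqref{triangular} and subtract the coboundary of this lift from $\widetilde w_\alpha$. This completes the induction.

By Lemma \ref{low}(3) and Proposition \ref{filtrations} we have
\[
B_1=\gr^1_{F_B}H^0=\gr^1_{F_A}H^0=A_1,
\]
so $w$ is admissible. Moreover $H^0(w)\cong H^0(\widetilde w)\cong H^0(w_{B_1})$ as $k$-algebras. Now apply Lemma \ref{admissible} to $(A,w)$ and to $(B,w_{B_1})$.
\end{proof}

\subsection{Del Pezzo varieties}
Being exceptional is unaffected by field extensions. So Theorem \ref{main} follows from Proposition \ref{nonexc} and the next result.

\begin{proposition}
If $A$ is exceptional then $A\otimes_k\bar k\cong B\otimes_k\bar k$.
\end{proposition}
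\begin{proof}
We may assume that $k=\bar k$. The $h$-vector of $A$ is $(1,c,1)$ with $c\ge3$, and so $A$ is Koszul \cite{CRV}. Hence $\HH^i(A)$ has weights $\ge-i$. By Proposition \ref{les} the space $H^{2d-1}$ is a quotient of $\HH^{2d-1}(A)$. By duality the $A$-weights on $H^0$ are therefore at most $2d-1-2a=3$.

We claim that $s(B)=2$. If not, then $B$ is not exceptional and $B_2\subset H^0$ by Corollary \ref{estimate}. Apply Lemma \ref{second} with $A$ and $B$ exchanged, and let $0\neq y\in B_1$ have second weight $\lambda\ge1$. As $B$ is reduced we have $y^2\neq0$. Thus $2\lambda\le3$ and $\lambda=1$. So the two gradings of $B$ coincide, and $F_A=F_B$. But then $s(A)=s(B)$ by Lemma \ref{low}(2), which is a contradiction.

For a classical generator $M$ of $\Dsg(\widehat A)$ the number
\[
\limsup_{i\to\infty}\bigl(\dim\Hom(M,M[i])\bigr)^{1/i}
\]
does not depend on $M$. The Poincar\'e series of $k$ is $(1+z)^d/(1-cz+z^2)$, so this number is the largest root of $z^2-cz+1$. For $c=1,2$ the ring is a complete intersection and the number is $1$. Hence $A$ and $B$ have the same value of $c$.

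So $\Proj A$ and $\Proj B$ are smooth del Pezzo varieties of the same dimension $\ge2$ and the same degree $c+2\ge5$. By the classification \cite{Fujita} these two numbers determine the polarized variety, with two exceptions:
\begin{itemize}
\item the surfaces of degree eight are $\PP^1\times\PP^1$ and the blow-up of $\PP^2$ in a point;
\item the threefolds of degree six are $\PP^1\times\PP^1\times\PP^1$ and the flag variety of $\PP^2$.
\end{itemize}

To separate these we use homotopy K-theory. Let $X=\Proj A$ and $L=\Oscr_X(1)$. As $\Sscr$ is the orbit category of $\Sscr^{\ZZ}$, the spectrum $KH(\Sscr)$ is the cone of $?(1)-\operatorname{id}$ acting on $KH(\Dsg^{\gr}(A))$ \cite{Tabuada}. By \S\ref{secfano} the latter is a direct summand of the connective spectrum $K(X)$. So $KH_0(\Sscr)$ is the Grothendieck group of graded $A$-modules, modulo $[A]$ and the classes $[M(1)]-[M]$. Taking for $M$ the coordinate ring of a point of $X$, we see that $[k]$ vanishes in this quotient. Hence
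\[
KH_0(\Dsg(\widehat A))=K_0(X)\big/\bigl(\ZZ[\Oscr_X]+([L]-1)K_0(X)\bigr).
\]
The determinant maps this group onto $\Pic(X)/\ZZ L$. For $\PP^1\times\PP^1$ the target is $\ZZ\oplus\ZZ/2\ZZ$. For the blow-up of $\PP^2$, with exceptional curve $E$, the class $([L]-1)[\Oscr_E]$ is that of a point, and so the group equals $\Pic(X)/\ZZ L\cong\ZZ$. For the two threefolds the Chern character and the hard Lefschetz theorem show that the group has rank $\operatorname{rk}\Pic(X)-1$. This is $2$ in the first case and $1$ in the second.
\end{proof}

\section{Twisted forms of the first Iyama--Yoshino example}\label{secIY}
We now prove Theorem \ref{counter}, so $k$ is again any perfect field. Let $X$ be the Severi--Brauer surface of $D$ and let $Y$ be the surface of lines in $X$. Then $Y$ is the Severi--Brauer surface of $D^\circ$. Let $A$ and $B$ be their anticanonical rings. These are homogeneous cones with $d=3$ and $a=1$.

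A Severi--Brauer variety determines its Brauer class (see \cite[Ch.\ 5]{GS}). We have $[D]\neq[D^\circ]$, since $[D]$ has order three. So $X\not\cong Y$. As $A$ and $B$ are the associated graded rings of $R_D$ and $R_{D^\circ}$, these two $k$-algebras are not isomorphic.

By Lemmas \ref{serre} and \ref{strict} it remains to prove the following.

\begin{lemma}
There is an equivalence ${}^\perp\Oscr_X\cong{}^\perp\Oscr_Y$.
\end{lemma}
\begin{proof}
The incidence divisor $F\subset X\times Y$ is defined over $k$. Let $\Phi:D^b(\coh X)\to D^b(\coh Y)$ be the Fourier--Mukai functor with kernel $\Oscr_F(-F)$. We claim that $\Phi(-)\otimes\omega_Y^{-1}$ restricts to the required equivalence.

This may be checked over $\bar k$. There $X$ and $Y$ are dual projective planes, and the kernel has the resolution $\Oscr(-2,-2)\to\Oscr(-1,-1)$. Put $V=H^0(\Oscr_X(1))$. We find
\begin{align*}
\Phi(\Oscr_X(1))&=\Oscr_Y(-1),\\
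\Phi(\Oscr_X(2))&=\cone\bigl(\Oscr_Y(-2)\to V\otimes\Oscr_Y(-1)\bigr)=T_Y(-2),
\end{align*}
where the second line is the Euler sequence. On morphisms $\Phi$ induces the canonical isomorphism
\[
V=\RHom(\Oscr_X(1),\Oscr_X(2))\to\RHom(\Oscr_Y(-1),T_Y(-2))=H^0(T_Y(-1)).
\]
Both pairs are exceptional, so $\Phi$ is fully faithful on ${}^\perp\Oscr_X=\langle\Oscr_X(1),\Oscr_X(2)\rangle$. By the Euler sequence the image is $\langle\Oscr_Y(-2),\Oscr_Y(-1)\rangle$. Tensoring with $\Oscr_Y(3)$ turns this into ${}^\perp\Oscr_Y$.
\end{proof}

\begin{remark}
Over $\bar k$ both categories are the derived category of the Kronecker quiver with three arrows. Our functor moves the preprojective objects by one place, so it is a reflection functor as in \cite[\S4.2]{KMV}. It replaces the space of arrows by its dual, which explains why $D$ is replaced by $D^\circ$.

This equivalence cannot map $A_1\subset H^0_1$ onto $B_1$, for then Lemma \ref{lift} and Proposition \ref{relative} would give $A\cong B$. In particular the bound on the Gorenstein parameter in Theorem \ref{graded} and the bound $n\ge3$ in Corollary \ref{fano}(1) cannot be improved over general fields.
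\end{remark}

\begin{thebibliography}{99}
\bibitem{Avramov} L.~Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math., vol. 166, Birkh\"auser, 1998, pp.~1--118.

\bibitem{BO} A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. \textbf{125} (2001), 327--344.

\bibitem{Buchweitz} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr., vol. 262, Amer. Math. Soc., 2021.

\bibitem{CRV} A.~Conca, M.~E.~Rossi and G.~Valla, \emph{Gr\"obner flags and Gorenstein algebras}, Compositio Math. \textbf{129} (2001), 95--121.

\bibitem{Drinfeld} V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem{Elagin} A.~Elagin, \emph{A categorical Torelli theorem for quartic del Pezzo surfaces}, arXiv:2603.26579.

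\bibitem{Fujita} T.~Fujita, \emph{On the structure of polarized manifolds with total deficiency one, I, II}, J. Math. Soc. Japan \textbf{32} (1980), 709--725; \textbf{33} (1981), 415--434.

\bibitem{GV} M.~Gerstenhaber and A.~Voronov, \emph{Homotopy $G$-algebras and moduli space operad}, Internat. Math. Res. Notices (1995), 141--153.

\bibitem{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem{HK} Z.~Hua and B.~Keller, \emph{Cluster categories and rational curves}, arXiv:1810.00749.

\bibitem{HR} D.~Huybrechts and J.~Rennemo, \emph{Hochschild cohomology versus the Jacobian ring, and the Torelli theorem for cubic fourfolds}, arXiv:1610.04128.

\bibitem{IY} O.~Iyama and Y.~Yoshino, \emph{Mutation in triangulated categories and rigid Cohen--Macaulay modules}, Invent. Math. \textbf{172} (2008), 117--168.

\bibitem{Kalck} M.~Kalck, \emph{Classifying dg-categories of matrix factorizations}, arXiv:2108.03292.

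\bibitem{Keller03} B.~Keller, \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.

\bibitem{Keller11} B.~Keller, \emph{Deformed Calabi--Yau completions}, J. Reine Angew. Math. \textbf{654} (2011), 125--180.

\bibitem{Keller18} B.~Keller, \emph{Singular Hochschild cohomology via the singularity category}, arXiv:1809.05121.

\bibitem{KMV} B.~Keller, D.~Murfet and M.~Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compositio Math. \textbf{147} (2011), 591--612. Numbering as in arXiv:0803.0720.

\bibitem{Lin} X.~Lin, \emph{Group action of Hochschild--Serre algebra and categorical reconstruction}, arXiv:2609.07562.

\bibitem{LRZ} X.~Lin, J.~Rennemo and S.~Zhang, \emph{IVHS via Kuznetsov components and categorical Torelli theorems for weighted hypersurfaces}, arXiv:2408.08266.

\bibitem{Loday} J.-L.~Loday, \emph{Cyclic homology}, Grundlehren Math. Wiss., vol. 301, Springer, 1998.

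\bibitem{Lunts} V.~Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010), 2977--3003.

\bibitem{Orlov} D.~Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, arXiv:math/0503632.

\bibitem{PS} L.~Pertusi and P.~Stellari, \emph{Categorical Torelli theorems: results and open problems}, arXiv:2201.03899.

\bibitem{Pirozhkov} D.~Pirozhkov, \emph{Categorical Torelli theorem for hypersurfaces}, arXiv:2208.13604.

\bibitem{Preygel} A.~Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.

\bibitem{Tabuada} G.~Tabuada, \emph{$\mathbb A^1$-homotopy invariants of dg orbit categories}, arXiv:1409.8241.

\bibitem{Yoshino} Y.~Yoshino, \emph{Cohen--Macaulay modules over Cohen--Macaulay rings}, London Math. Soc. Lecture Note Ser., vol. 146, Cambridge Univ. Press, 1990.
\end{thebibliography}
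\end{document}
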